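\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\A{{\mathbb A}}
\def\T{{\mathbb T}}
\def\g{{\mathfrak g}}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\def\Hc{{\mathcal H}}
\def\Tc{{\mathcal T}}
\def\Ad{\mathop{\rm Ad}\nolimits}
\def\ad{\mathop{\rm ad}\nolimits}
\def\disc{\mathop{\rm disc}\nolimits}
\def\val{\mathop{\rm val}\nolimits}
\def\hgt{\mathop{\rm ht}\nolimits}
\def\la{\langle}
\def\ra{\rangle}

\title{Non-Escape of Mass in Rank One\\ via Discriminants and Triples of Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

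\begin{verse}
{\em Questa montagna \`e tale,\\
che sempre al cominciar di sotto \`e grave\\
------ Dante, Purg. IV 88-89}
\end{verse}

The arithmetic form of the quantum unique ergodicity conjecture (\cite{RS}, \cite{SV}) predicts that the mass $|\varphi|^2$ of Hecke--Maass forms on a congruence locally symmetric space becomes equidistributed as the eigenvalue grows. When the space is not compact, part of the problem is to show that no mass disappears into the cusps. This part is not addressed by measure rigidity, which only describes the mass that remains. It is known for ${\rm SL}_2$ over number fields (\cite{So}, \cite{Za}) and for a quotient of hyperbolic $4$-space \cite{FS1}.

In this paper we prove that there is no escape of mass on any congruence quotient of a rank one symmetric space: real, complex and quaternionic hyperbolic spaces of every dimension, and the Cayley plane. The mass above height $h$ is at most $Ce^{-ch}$, uniformly in the cusp form. The same proof applies to every almost simple group of rational rank one, including the forms of $E_6$, $E_7$ and $E_8$, for sequences that are non-degenerate in the sense of \cite{SV}. It uses no bound towards the Ramanujan conjecture and no case by case analysis.

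The main step is a local inequality. Attach to a point of the space some rational datum, which may or may not degenerate modulo a prime $p$. We show that, for a Hecke eigenfunction, the mass where the datum does not degenerate is at most a constant times the mass, slightly lower in the cusp, where it does. The constant is independent of $p$, although the stabilizer of the datum may be far from tempered.

The product formula, on the other hand, limits the number of primes at which a datum can degenerate. At height $h$ the cusp leaves room for the Hecke operators at all primes up to $e^{ch}$, so the mass at that height has to be small.

We apply this to two kinds of data. The first is a Fourier mode, whose discriminant is bounded in terms of the frequency $\Lambda$ of the form. This confines the mass to heights $O(\log\log\Lambda)$. The second is a triple of cusps visited by one geodesic within a time $T$. It handles the remaining heights, since a geodesic that spends a definite proportion of its time at height $h$ has to visit three different cusps. The two arguments run in parallel:

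\begin{center}
\begin{tabular}{|c|c|}\hline
Fourier mode $\xi$ & Triple of cusps \\ \hline
Stabilizer $R\ltimes N$ & Reductive stabilizer \\ \hline
$p$ divides $\disc\xi$ & Two cusps are not opposite mod $p$ \\ \hline
$\sum \log p\ll \log\Lambda$ & $\sum\log p\ll T$ \\ \hline
Mass $\ll e^{-ch}\log\Lambda$ & Mass $\ll e^{-ch}\,T$ \\ \hline
Heights above $\log\log\Lambda$ & Heights below $\log\log\Lambda$ \\ \hline
\end{tabular}
\end{center}

Groups of higher rational rank are not treated here. When $G(\R)$ has factors of higher rank and the spectral parameters are degenerate, we only obtain the estimate of the left column.

The paper is divided as follows.
\begin{itemize}
\item Sections 1 and 2 state the result and review earlier work.
\item Sections 3 and 4 describe the two kinds of data and prove the local inequality.
\item Section 5 derives the two global estimates, and Section 6 combines them by means of a microlocal lift.
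\end{itemize}

\section{Cusps and Hecke Eigenfunctions}

Let $G$ be a simply connected, almost simple group over $\Q$, of $\Q$-rank one. It need not be absolutely simple, so groups over number fields are included. We fix a compact open subgroup $K_f\subset G(\A_f)$ and let
$$X=G(\Q)\backslash G(\A)/K_f=\Gamma\backslash G(\R).$$
Unless otherwise stated, constants depend only on $X$ and on the choices made in this section.

Let $A$ be a maximal $\Q$-split torus, $M$ its centralizer and $P=MN$ a minimal parabolic subgroup. The torus $A$ grades the Lie algebra as $\g=\bigoplus_{|j|\le2}\g_j$, with ${\mathfrak n}=\g_1\oplus\g_2$, where $\g_2$ may be zero. Let $V=\bigwedge^{\dim N}\g$ and let $v_0\in V(\Q)$ span $\bigwedge^{\dim N}{\mathfrak n}$. The stabilizer of this line is $P$, which acts on it by a character $\delta_P$. The rational characters of $M$ form a group of rank one.

Let ${\mathcal C}\subset V$ be the closed cone of multiples of vectors of $Gv_0$. By a {\em cusp} we mean a rational line $\zeta\subset{\mathcal C}$, that is, a point of $G(\Q)/P(\Q)$. We write $B$ for the Killing form and for the form it induces on $V$. Distinct minimal parabolic subgroups are opposite, so $B(v,v')\neq0$ when $v,v'$ span distinct cusps.

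Choose a $K_f$-stable lattice in $\g(\Q)$ on which $B$ is integral, and a Cartan involution inverting $A$, with fixed group $K_\infty$. They define norms at all places $w$, with $|B(v,v')|_w\le\|v\|_w\|v'\|_w$. For a cusp $\zeta=\Q v$ put
$$H_\zeta(g)=-\sum_w\log\|g_w^{-1}v\|_w,\qquad \hgt(g)=\max_\zeta H_\zeta(g).$$
The product formula gives
\begin{equation}\label{two}
H_\zeta+H_{\zeta'}\le0\qquad(\zeta\ne\zeta').
\end{equation}
Thus $\{\hgt>0\}\subset G(\Q)\backslash G(\A)$ is identified with $\{H>0\}\subset P(\Q)\backslash G(\A)$, where $H=H_{\Q v_0}$. By reduction theory \cite{Bo} the sets $\{\hgt\le h\}$ are compact in $X$. Together with \eqref{two}, this shows that for each $h$
\begin{equation}\label{mult}
\sup_g\ \#\{\zeta:\ H_\zeta(g)\ge-h\}<\infty.
\end{equation}

We fix a number field splitting a maximal torus of $M$. A prime is {\em good} if it splits completely in this field and is sufficiently large. For such $p$ the group $G$ is split over $\Z_p$, all the above data have good reduction, and $K_p=G(\Z_p)$ is a direct factor of $K_f$. By Chebotarev's theorem, for large $Q$,
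\begin{equation}\label{cheb}
\sum_{p\le Q,\ p\ {\rm good}}\log p\gg Q.
\end{equation}

\begin{lem}\label{weights}
1) A maximal $\Q$-split torus fixes no nonzero vector of ${\mathcal C}(\Q)$.

2) Let $p$ be good, and decompose $v\in{\mathcal C}(\Q_p)$ under a maximal torus split over $\Z_p$. Then $\|v\|_p=\max_{\mu\ne0}\|v_\mu\|_p$.

3) Decompose $v\in{\mathcal C}(\R)$ under a fixed maximal split torus of a simple factor of $G(\R)$. Then $\|v\|_\infty\asymp\max_{\mu\ne0}\|v_\mu\|_\infty$.
\end{lem}

{\it Proof.} A torus that fixes a nonzero vector of ${\mathcal C}$ lies in a conjugate $P'$ of $P$ and in the kernel of $\delta_{P'}$. But a maximal split torus contained in $P'$ has a cocharacter with positive weights on the unipotent radical. This gives 1). Applied over ${\mathbb F}_p$ to the reduction of a primitive vector, it gives 2). As $G$ is almost simple over $\Q$, the group $P'$ meets each real simple factor in a proper parabolic subgroup. Hence 3) follows in the same way, using the compactness of the unit sphere of ${\mathcal C}(\R)$. $\Box$

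A {\em Hecke eigenfunction} is a unit vector $\varphi\in L^2(X)$ which is an eigenvector of the spherical Hecke algebra $\Hc_p$ for all good $p$. We write $\mu_\varphi=|\varphi|^2dx$. The {\em frequency} $\Lambda$ of a smooth vector is defined by $\Lambda^2=\sum\|Z_i\varphi\|^2$, for an orthonormal basis $Z_i$ of $\g(\R)$. A {\em Hecke--Maass cusp form} is a cuspidal, $K_\infty$-invariant Hecke eigenfunction which is an eigenfunction of the invariant differential operators. Its Laplace eigenvalue is $\Lambda^2$.

\begin{defn}\label{reg}
A Hecke--Maass cusp form is $\varepsilon$-{\em regular} if, on at least one simple factor $G_*$ of $G(\R)$, its spectral parameter is $i\nu$ with $\nu$ real and $|\alpha(\nu)|\ge\varepsilon\Lambda$ for all restricted roots $\alpha$ of $G_*$.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
For every $\varepsilon>0$ there are $C,c>0$ such that every $\varepsilon$-regular Hecke--Maass cusp form on $X$ satisfies
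$$\mu_\varphi(\hgt>h)\le Ce^{-ch}\qquad\forall h\ge0.$$
If all simple factors of $G(\R)$ have real rank one, such a bound holds for all Hecke--Maass cusp forms.
\end{thm}

A sequence is non-degenerate \cite{SV} when its spectral parameters tend to infinity and all their limit directions are regular. Its terms are then eventually $\varepsilon$-regular for a fixed $\varepsilon$. We therefore obtain:

\begin{cor}
On a congruence quotient of a rank one symmetric space, every weak-$*$ limit of the measures $\mu_\varphi$ of Hecke--Maass cusp forms is a probability measure. The same holds on every $X$ as above along non-degenerate sequences.
\end{cor}

\section{Earlier Results}

Lindenstrauss \cite{Li} proved that on a congruence surface every limit of the $\mu_\varphi$ is a multiple of the volume. Soundararajan \cite{So} showed that on the modular surface the multiple is one. He proved an inequality for multiplicative functions that obey the Hecke relations, by sorting the indices of the Fourier coefficients according to their prime factors. Zaman \cite{Za} extended this to number fields.

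De Faveri and Shem-Tov \cite{FS1} treated ${\rm SV}_2(\Z)\backslash{\mathbb H}^4$. There the number of terms in the Hecke relations grows with $p$, and they control these terms by unique factorization of quaternions. To our knowledge no other groups have been treated in the literature. Without Hecke operators, Cohen, Li and Tao \cite{CLT} control the mass in the cusps of a hyperbolic surface by the mass in a compact region.

The difficulty caused by long Hecke relations also appears when one bounds the mass near an orbit of a subgroup. Amplification works for subgroups that are small in the sense of Marshall \cite{Mar}, see \cite{SS}. In \cite{FS2} de Faveri and Shem-Tov went beyond this for the Pitale lifts on ${\mathbb H}^4$, with an explicit combination of Hecke operators in which the contribution of a large subgroup cancels. Lemma \ref{amp} below is a general construction of that kind.

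Connes and Marcolli (\cite{CM}, \S1.8) compute from Hecke relations the probability that a prime divides the determinant of a $\Q$-lattice, and sum over primes to find the support of a KMS state. Section 5 uses a count of this type, with an inequality in place of their exact formula.

The microlocal lift inside a representation goes back to Zelditch, Wolpert and Lindenstrauss. Silberman and Venkatesh \cite{SV} constructed it in general and derived its invariance from the center of the enveloping algebra, and logarithmic times were studied in \cite{AS}. We prove in Section 6 the quantitative version that we need.

\section{Fourier Modes and Triples of Cusps}

We fix a good prime $p$, and write $K=K_p$. Choose a Borel subgroup and a split maximal torus over $\Z_p$. Let $X_*$ be the cocharacter lattice, $W$ the Weyl group, $\rho$ the half sum of positive roots, $U$ the unipotent radical and $I\supset U(\Z_p)$ the Iwahori subgroup. Let $\Omega$ be the set of nonzero weights of $V$. The root datum and $\Omega$ do not depend on $p$.

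To each datum we attach a connected $\Q$-subgroup $S$, a class of unitary representations $\sigma$ of $S(\Q_p)$, and a {\em level} $\ell:G(\Q_p)\to\Z$.

{\bf Fourier modes.} Let $j\in\{1,2\}$ and $0\ne\xi\in\g_{-j}(\Q)$. Put $N_1=N$ and $N_2=\exp\g_2$. With $\psi$ the standard character of $\A/\Q$, the formula $\psi_\xi(\exp Z)=\psi(B(\xi,Z))$ defines a character of $N_j(\A)$, invariant under conjugation by $N(\A)$.

By the Jacobson--Morozov theorem, $\xi$ lies in a rational ${\mathfrak{sl}}_2$-triple whose semisimple element is in $\g_0$. That element comes from a rational cocharacter of $M$, hence of $A$, and it acts on $\g_j$ by $2$. This has three consequences. The centralizer $R$ of $\xi$ in $M$ is the centralizer of the triple, so it is reductive. For $j=2$ the form $B(\xi,[\cdot,\cdot])$ on $\g_1$ is non-degenerate. Finally, the polynomial
$$\disc\xi:=\det\big((\ad\xi)^2:\g_j\to\g_{-j}\big),$$
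computed in fixed rational bases, does not vanish at $\xi$. For $m\in M$ we have, at every place,
\begin{equation}\label{disc}
|\disc(\Ad(m)^{-1}\xi)|=|\det(m|\g_j)|^2\,|\disc\xi|=|\delta_P(m)|^\kappa\,|\disc\xi|,
\end{equation}
where $\kappa>0$ depends only on $j$.

We take $S=R^\circ N$, and we allow any $\sigma$ in which $N_j(\Q_p)$ acts by the scalar $\psi_\xi$. For $g=nmk$ we let
\begin{equation}\label{lev1}
\ell(g)=\val_p\disc(\Ad(m)^{-1}\xi)=\val_p\disc\xi+\kappa\log_p\|g^{-1}v_0\|_p.
\end{equation}

{\bf Triples of cusps.} Let $\zeta_1,\zeta_2,\zeta_3$ be distinct cusps. They have rational generators $v_i$ for which the three products $B(v_i,v_{i'})$, $i\neq i'$, have a common value $\beta\ne0$: multiply each generator by the product of the other two. The vector $v=(v_1,v_2,v_3)\in V^3$ is then unique up to a scalar. We take for $S$ the identity component of its stabilizer, we allow any $\sigma$, and we let
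\begin{equation}\label{lev2}
\ell(g)=\log_p\Big(\max_i\|g^{-1}v_i\|_p^2\,/\,|\beta|_p\Big)\ge0,\qquad\kappa=2.
\end{equation}

The orbit of $v$ is closed. Otherwise, by Kempf's theorem \cite{Ke}, $x(t)v$ would have a limit as $t\to0$, for some nontrivial rational cocharacter $x$. The components of the limit would be fixed by $x$, and would be nonzero since their products are still $\beta$. This contradicts Lemma \ref{weights}. In particular $S$ is reductive, by Matsushima's theorem.

In both cases $S(\Q_p)$ is unimodular. We put $Y=S(\Q_p)\backslash G(\Q_p)$, with an invariant measure, and view $\ell$ as a function on $Y/K$. A {\em section} is a function $F$ on $G(\Q_p)$, with values in the space of $\sigma$, such that $F(sg)=\sigma(s)F(g)$.

\begin{lem}\label{data}
1) $S$ is the identity component of the stabilizer of a vector $u$ in an algebraic representation of $G$.

2) For each $g$ there are $c_\mu\in\R\cup\{-\infty\}$ such that
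$$\ell(g\lambda(p))=\max_{\mu\in\Omega}\,(c_\mu+\kappa\la\mu,\lambda\ra)\qquad\forall\lambda\in X_*.$$

3) Right $K$-invariant sections vanish where $\ell<0$. Right $I$-invariant sections vanish where $\ell<-C_0$, with $C_0$ depending only on $G$, and their supports meet $\{\ell\le0\}$ inside a fixed compact subset of $Y$.
\end{lem}

{\it Proof.} Statement 2) follows from Lemma \ref{weights}. For a triple, 1) holds with $u=v$, and 3) holds because the orbit is closed, so that $g\mapsto g^{-1}v$ is proper on $Y$.

For a Fourier mode take $u=(v_0,\xi\wedge v')$, where $v'$ spans the top exterior power of $\bigoplus_{i>-j}\g_i$. By \eqref{disc} the rational characters of $M$ are trivial on $R^\circ$, so $S$ fixes $u$. Conversely, a connected group fixing $u$ lies in $P$ and in the kernel of $\delta_P$. It then fixes $v'$, so its image in $M$ fixes $\xi$. This gives 1).

Let $F$ be $K$-invariant with $F(nmk)\ne0$. Then $\psi_\xi$ is trivial on $mN_j(\Z_p)m^{-1}$, so $\Ad(m)^{-1}\xi\in\g_{-j}(\Z_p)$ and $\ell\ge0$. If $F$ is only $I$-invariant, we use the first congruence subgroup of $K$ and get $\Ad(m)^{-1}\xi\in p^{-1}\g_{-j}(\Z_p)$. This bounds $\ell$ from below. If also $\ell\le0$, then $\Ad(m)^{-1}\xi$ lies in a compact subset of $\{\disc\ne0\}$. At any point $\xi'$ of $\{\disc\ne0\}$ one has $[\g_0,\xi']=\g_{-j}$. So the orbits of $M(\Q_p)$ there are open, hence closed, and the orbit map is proper on $R^\circ(\Q_p)\backslash M(\Q_p)$. $\Box$

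We also recall the structure of irreducible $\sigma$. For a reductive $p$-adic group, or a finite central extension of one, irreducible unitary representations are admissible, and the length of their Jacquet modules is at most the order of the Weyl group. These are consequences of uniform admissibility and the geometric lemma (\cite{BZ}, \cite{FR}, and \cite{FP}, \S6, for central extensions). This applies directly to a triple.

For a Fourier mode, the Stone--von Neumann theorem gives $\sigma=\tau\otimes\omega$. Here $\tau$ is an irreducible unitary representation of a two-fold cover of $R^\circ(\Q_p)$, while $\omega$ is the character $\psi_\xi$ if $j=1$ and the Heisenberg--Weil representation attached to $\g_1$ if $j=2$ (\cite{MVW}, Chapter 2). Since $\omega$ is admissible under $N(\Q_p)$, the representation $\sigma$ is admissible in all cases.

\section{The Local Inequality}

A character $\chi$ of $\Hc_p$ is {\em Hermitian} if $\chi(f^*)=\overline{\chi(f)}$. This is the case for the eigenvalues of a Hecke eigenfunction. The aim of this section is the following result, in which no growth condition is imposed on $F$.

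\begin{thm}\label{local}
There is a constant $C$, depending only on $G$, with the following property. Let $p$ be good, let $(S,\sigma,\ell)$ be as in Section 3, and let $F$ be a $K$-invariant section on which $\Hc_p$ acts by a Hermitian character. Then
$$\int_{Y,\ \ell=0}\|F\|^2\le C\int_{Y,\ 0<\ell\le C}\|F\|^2.$$
\end{thm}

The section $F$ is determined by countably many values. A decomposition of $\sigma$ as a direct integral of irreducible representations therefore decomposes $F$ into eigenfunctions, and both sides into integrals. So we assume from now on that $\sigma$ is irreducible. In this section ``bounded'' means bounded in terms of $G$ alone.

For dominant $\lambda$, the operators
\begin{equation}\label{theta}
(\theta_\lambda F)(g)=p^{-\la\rho,\lambda\ra}\sum_{n\in U(\Z_p)/\lambda(p)U(\Z_p)\lambda(p)^{-1}}F(gn\lambda(p))
\end{equation}
act on $I$-invariant sections and satisfy $\theta_\lambda\theta_{\lambda'}=\theta_{\lambda+\lambda'}$. Let $E$ be the space of $I$-invariant sections supported in $\{\ell\le0\}$. By Lemma \ref{data} and admissibility it is finite dimensional, though its dimension may grow with $p$. Let $E_0\subset E$ be the subspace of $K$-invariant sections. They are supported on $\{\ell=0\}$.

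In the manner of Lax and Phillips \cite{LP}, we compress $\theta_\lambda$ to the operator $\Theta_\lambda=1_{\ell\le0}\,\theta_\lambda$ on $E$. We fix a subdivision of the dominant chamber into finitely many rational simplicial cones, on each of which every $\mu\in\Omega$ has constant sign.

\begin{lem}\label{semi}
1) If $\lambda,\lambda'$ lie in the same cone, then $\Theta_\lambda\Theta_{\lambda'}=\Theta_{\lambda+\lambda'}$.

2) There is a bounded $C_1$ such that $\Theta_\lambda=0$ whenever $|\la\mu,\lambda\ra|\ge C_1$ for all $\mu\in\Omega$.
\end{lem}

{\it Proof.} Each term of $(\theta_\lambda\theta_{\lambda'}F)(g)$ corresponds to a path $g$, $gn\lambda(p)$, $gn\lambda(p)n'\lambda'(p)$. With $g'=gn\lambda(p)n'\lambda(p)^{-1}$, the levels of these three points are the values of $y\mapsto\ell(g'y(p))$ at $0$, $\lambda$ and $\lambda+\lambda'$. By Lemma \ref{data}, this function is a maximum of affine functions with slopes $\kappa\mu$, $\mu\in\Omega$.

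In case 1) each affine function is monotone along the path. If both ends have level $\le0$, then so does the middle point, and the intermediate cutoff has no effect.

For 2), write $\lambda=\lambda_1+\lambda_2$ with $\lambda_i$ dominant and $\lambda_1-\lambda/2$ bounded. An affine function of slope $\kappa\mu$ that is $\le0$ at $0$ and at $\lambda$ is at most $-\kappa|\la\mu,\lambda\ra|/2+O(1)$ at $\lambda_1$. For $F\in E$ and $\ell(g)\le0$, a nonzero term of $(\theta_{\lambda_1}(\theta_{\lambda_2}F))(g)$ would thus be a value of $\theta_{\lambda_2}F$ at a level below $-C_0$. There are no such values, by Lemma \ref{data}. $\Box$

\begin{lem}\label{eig}
For a nonzero dominant $x\in X_*$, the number of distinct eigenvalues of $\Theta_x$ is bounded.
\end{lem}

{\it Proof.} Let $a=x(p)$ and let $U_x\subset U$ be the subgroup on which $x$ has positive weights. The representatives in \eqref{theta} can be taken in $U_x(\Z_p)$. Let $\Theta_xF=bF$ with $F\ne0$ and $b\ne0$.

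If $F(g)\ne0$, we find successively $n_1,n_2,\dots$ with $F(gn_1a\cdots n_ia)\ne0$. The product $n=n_1(an_2a^{-1})(a^2n_3a^{-2})\cdots$ converges in $U_x(\Z_p)$, and $F(gna^i)\ne0$ for all $i\ge0$. The support of $F$ is compact in $Y$, so the vectors $a^{-i}(gn)^{-1}u$ stay in a compact set. We have shown:
\begin{equation}\label{star}
\begin{array}{c}\hbox{if $F(g)\ne0$, then for some $n\in U_x(\Z_p)$ the vector $(gn)^{-1}u$}\\ \hbox{has no component of positive $x$-weight.}\end{array}
\end{equation}
Moreover $a^{-i}(gn)^{-1}u$ converges to a vector fixed by $x$. Taking a limit point of $gna^i$ in $Y$, we get $g_0$ such that $F(g_0)\ne0$ and $x$ fixes $u_0=g_0^{-1}u$. Thus $x$ is a cocharacter of $S_0=g_0^{-1}Sg_0$. We transport $\sigma$ to $S_0(\Q_p)$.

Suppose $F(g_0n_1a)\ne0$. By \eqref{star} we can change $n_1$ within its coset so that $n_1^{-1}u_0$ has no component of positive weight. But $n_1^{-1}u_0-u_0$ has only such components. Hence $n_1$ fixes $u_0$ and, being unipotent, lies in $S_0$. With $U_0=U_x(\Z_p)\cap S_0$ and $y=F(g_0)$, the eigenvalue equation becomes
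$$b\,p^{\la\rho,x\ra}\,y=\sum_{n\in U_0/aU_0a^{-1}}\sigma(na)\,y.$$
Iterating it, we see that the average of $y$ over $a^{-i}U_0a^i$ is nonzero for all $i$. So $y$ has nonzero image in the coinvariants $J$ of the smooth vectors of $\sigma$ under $(U_x\cap S_0)(\Q_p)$. It follows that $b\,p^{\la\rho,x\ra}/[U_0:aU_0a^{-1}]$ is an eigenvalue of $a$ on $J$.

The index and the eigenvalues on $J$ depend only on the $S(\Q_p)$-conjugacy class of the cocharacter $g_0xg_0^{-1}$. There are at most $|W|$ such classes, since each one meets a fixed maximal split torus of $S$, which we take in $R^\circ$ for a Fourier mode.

For a triple, $J$ has bounded length and $a$ is central in the Levi subgroup, so $a$ has boundedly many eigenvalues. For a Fourier mode we first take coinvariants under the part of $U_x$ that lies in $N$. The coinvariants of $\omega$ are $\psi_\xi$ if $j=1$. If $j=2$, the mixed model \cite{MVW} identifies them with the Heisenberg representation attached to the $x$-fixed part of $\g_1$. On them a lift of $a$ acts by a scalar, and the part of $U_x$ that lies in $R$ acts trivially. So $J$ is their tensor product with a Jacquet module of $\tau$. The latter has bounded length, and the square of a lift of $a$ is central in the covering Levi subgroup. The conclusion follows. $\Box$

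We now use the Satake isomorphism to identify $\Hc_p$ with the $W$-invariant Laurent polynomials in the monomials $z^\lambda$, $\lambda\in X_*$. Put $t=1/p$ and
$$D=\prod_{\alpha>0}\frac{1-z^{-\alpha}}{1-tz^{-\alpha}},$$
where $\alpha$ runs over positive coroots. Let $T_\lambda=p^{-\la\rho,\lambda\ra}1_{K\lambda(p)K}$, and let $W_\lambda(t)$ be the Poincar\'e polynomial of the stabilizer of $\lambda$. Macdonald's formula and the orthogonality relations \cite{Mac} give
\begin{equation}\label{mac}
T_\lambda=W_\lambda(t)^{-1}\sum_{w\in W}w(z^\lambda D^{-1}),\qquad f=\sum_{\lambda\ {\rm dominant}}[z^\lambda](fD)\;T_\lambda.
\end{equation}
Here $[z^\lambda]$ denotes a coefficient in the ring of formal series supported in finitely many translates of the negative coroot cone. Counting cosets, we get for $e,e'\in E_0$
\begin{equation}\label{coef}
\la T_\lambda e,e'\ra=\frac{W_0(t)}{W_\lambda(t)}\,\la\Theta_\lambda e,e'\ra.
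\end{equation}

The next lemma provides the amplifier. The idea is to remove, by a polynomial of bounded degree, the part of the spectrum that is further from being tempered than $\chi$.

\begin{lem}\label{amp}
For each Hermitian $\chi$ there is $f\in\Hc_p$, in the span of the $T_\lambda$ with bounded $\lambda$, such that $f(\chi)=1$ and, for all $e\in E_0$,
$$fe\perp E_0,\qquad\|fe\|\le C\|e\|,$$
with $C$ bounded.
\end{lem}

{\it Proof.} We view $\chi$ as a point of the dual torus, with $|\chi^\lambda|=\exp\la\gamma,\lambda\ra$ and $\gamma$ dominant. Since $\chi$ is Hermitian, $-w_0\gamma=\gamma$. Let $\T$ be the compact set on which $|z^\lambda|=\exp\la\gamma+2\rho,\lambda\ra$ for all $\lambda$, and let $\|\cdot\|_\T$ be the sup norm on it. Then $\|f^*\|_\T=\|f\|_\T$ on $\Hc_p$.

Let ${\mathcal B}$ be the set of pairs $(x,b)$, where $x$ is the primitive generator of an edge of one of our cones and $b$ is an eigenvalue of $\Theta_x$. Its size is bounded, by Lemma \ref{eig}. Call the pair {\em large} if $|b|\ge2\exp\la\gamma,x\ra$, and put
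$$\Delta=\prod_{(x,b)\ {\rm large}}\ \prod_{w\in W}(1-z^{wx}/b)\in\Hc_p.$$
The degree of $\Delta$ is bounded. Since $\la\gamma,wx\ra\le\la\gamma,x\ra$, we have
\begin{equation}\label{delta}
|\Delta(\chi)|\gg1,\qquad\|\Delta\|_\T\ll1.
\end{equation}

We first show that
\begin{equation}\label{norm}
\|\Delta f_1e\|\le\|\Delta f_1\|_\T\,\|e\|\qquad\forall f_1\in\Hc_p,\ e\in E_0.
\end{equation}
Let $Z=\sum\la T_\lambda e,e\ra z^{-\lambda}$, summed over dominant $\lambda$. By \eqref{mac}, $\la f_2e,e\ra$ is the constant term of $f_2DZ$, for any $f_2\in\Hc_p$. The lattice points in the relative interior of a cone with edges $x_i$ form a finite disjoint union of sets $y+\sum\Z_{\ge0}x_i$, and $W_\lambda(t)$ is constant on them. So by \eqref{coef} and Lemma \ref{semi}, $Z$ is a finite linear combination of series
$$z^{-y}\Big\la\Theta_y\prod_i(1-z^{-x_i}\Theta_{x_i})^{-1}e,\ e\Big\ra.$$
Hence $Z$ is a Laurent polynomial times $\prod_{\mathcal B}(1-bz^{-x})^{-k}$, for some $k$. Multiplication by $\Delta^k$ cancels the factors of the large pairs. For the other pairs $|bz^{-x}|<2\exp(-\la2\rho,x\ra)<1$ on $\T$. Thus $\Delta^kDZ$ converges absolutely on $\T$, and
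$$|\la\Delta^kf_2e,e\ra|\le C'\|f_2\|_\T.$$

We have no control of $k$ and $C'$, but they disappear on taking high powers, as in \cite{CHH}. Let $m_e$ be the spectral measure of $e$ for the commuting normal operators $\Hc_p$. For $f_3\in\Hc_p$, the choice $f_2=\Delta^{*k}(f_3^*f_3)^n$ gives
$$\int|\Delta|^{2k}|f_3|^{2n}\,dm_e\le C''\|f_3\|_\T^{2n}\qquad\forall n.$$
Therefore $|f_3|\le\|f_3\|_\T$ almost everywhere on $\{\Delta\ne0\}$. Taking $f_3=\Delta f_1$ proves \eqref{norm}.

Now let
$$Q_\lambda=\sum_{w\in W}w\Big(z^\lambda\prod_{\alpha>0}(1-tz^{-\alpha})\Big),\qquad\Delta\prod_{\alpha>0}(1-z^{-\alpha})=\sum_ya_yz^y.$$
The exponents $y$ lie in a fixed finite set, which we enlarge to contain the negatives of all sums of distinct positive coroots. Fix a bounded $\lambda_0$ such that, for all $n\ge1$ and all these $y$, the element $n\lambda_0+y$ is strictly dominant and satisfies the condition of Lemma \ref{semi}, 2). For $\lambda=n\lambda_0$, formula \eqref{mac} gives $\Delta Q_\lambda=\sum a_yT_{\lambda+y}$. By \eqref{coef} this operator maps $E_0$ to its orthogonal complement.

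By Dirichlet's principle there is $1\le n\le6^{|W|}$ such that all the numbers $\chi^{w\lambda}$ have argument in $[-\pi/3,\pi/3]$. Then $|\sum_w\chi^{w\lambda}|\ge\frac12\exp\la\gamma,\lambda\ra$. Each remaining term of $Q_\lambda(\chi)$ has modulus at most $t\exp\la\gamma,\lambda\ra$. As $p$ is large,
$$|Q_\lambda(\chi)|\ge\tfrac14\exp\la\gamma,\lambda\ra\gg\|Q_\lambda\|_\T.$$
By \eqref{delta} and \eqref{norm}, $f=\Delta Q_\lambda/(\Delta Q_\lambda)(\chi)$ has the required properties. $\Box$

{\it Proof of Theorem \ref{local}.} Let $e=1_{\ell=0}F\in E_0$ and let $f$ be as in Lemma \ref{amp}. The section $fe$ is compactly supported, $K$-invariant and orthogonal to $E_0$. Since $f$ has bounded degree, $fe$ is supported in $\{0<\ell\le C\}$. As $f^*F=F$, we get
$$\|e\|^2=\la F,e\ra=\la F,fe\ra\le C\,\|e\|\,\|1_{0<\ell\le C}F\|.\qquad\Box$$

\section{Counting the Degenerate Primes}

We first restate Theorem \ref{local} for functions on $G(\A)$. Let $\phi$ be a $K_p$-invariant function on $S(\Q)\backslash G(\A)$ which is an eigenfunction of $\Hc_p$ for a Hermitian character. For a Fourier mode we require that it transform under $N_j(\A)$ by $\psi_\xi$. Let ${\mathcal E}\subset S(\Q)\backslash G(\A)$ be a Borel set invariant under $G(\Q_p)$ on the right, and under $N_j(\A)$ on the left for a Fourier mode. We write $\ell_p(g)=\ell(g_p)$, and assume that $\phi$ is square integrable on the parts of ${\mathcal E}$ where $\ell_p$ is bounded. Then
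\begin{equation}\label{glob}
\int_{{\mathcal E},\ \ell_p=0}|\phi|^2\le C\int_{{\mathcal E},\ 0<\ell_p\le C}|\phi|^2.
\end{equation}
Indeed, $F(g_p)(s,g^p)=(1_{\mathcal E}\phi)(sg_p,g^p)$ defines a section for the representation of $S(\Q_p)$ by right translation on $L^2(S(\Q)\backslash(S(\Q_p)\times G(\A^p)))$, or on its $\psi_\xi$-isotypic part. We may replace $S(\Q)$ by a group containing it with finite index, if that group preserves $\phi$, ${\mathcal E}$ and $\ell_p$.

\begin{prop}\label{high}
There is $c_1>0$ such that every smooth cuspidal Hecke eigenfunction of frequency $\Lambda$ satisfies
$$\mu_\varphi(\hgt>h)\ll e^{-c_1h}\log(2+\Lambda)\qquad\forall h\ge0.$$
\end{prop}

{\it Proof.} Let $\Xi$ be the set of nonzero vectors of $\g_{-1}(\Q)\cup\g_{-2}(\Q)$. For $\xi\in\Xi$, let $\varphi_\xi$ be the Fourier coefficient of $\varphi$ along $(N_j,\psi_\xi)$. We let $P(\Q)$ act on $\Xi$ through $M(\Q)$, and consider the measure $\fm=|\varphi_\xi(g)|^2dg$ on $P(\Q)\backslash(\Xi\times G(\A))$. Expand $\varphi$ along $N_2$, and expand the constant term of that expansion along $N/N_2$. Since $\varphi$ is cuspidal, Parseval's formula gives
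$$\fm(H>h)=\mu_\varphi(\hgt>h)\qquad(h\ge0).$$
By \eqref{mult} the left side is also finite for negative $h$. The levels $\ell_p(\xi,g)$ are well defined on this space, and nonnegative almost everywhere.

By \eqref{lev1}, the function $H+\kappa^{-1}\ell_p\log p$ does not depend on $g_p$. We apply \eqref{glob} to $\varphi_\xi$ and to the set where this function exceeds $h$, and we sum over the orbits of $M(\Q)$ in $\Xi$. This gives
$$\fm(H>h,\ \ell_p=0)\le C\,\fm(H>h-C_2\log p,\ \ell_p>0).$$
Hence $\fm(H>h)\le(C+1)\,\fm(H>0,\ \ell_p>0)$ for all good $p\le e^{h/C_2}$. We multiply by $\log p$ and sum. For large $h$, \eqref{cheb} yields
\begin{equation}\label{sum}
\fm(H>h)\ll e^{-h/C_2}\int_{H>0}\ \sum_{p\ {\rm good}}\ell_p\log p\ d\fm.
\end{equation}

Write $g=nmk$, with $k$ in a fixed compact subset of $G(\A)$ whose components at $\infty$ and at the good primes are $K_\infty$ and $K_p$. Put $\xi_g=\Ad(m)^{-1}\xi\in\g_{-j}(\A)$. When $\varphi_\xi(g)\ne0$, invariance under $K_f$ confines the finite part of $\xi_g$ to a fixed compact set. When $H(g)>0$, \eqref{disc} and the product formula give $\prod_w|\disc\xi_g|_w\gg1$. Thus
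$$\sum_{p\ {\rm good}}\ell_p\log p\le\log|\disc\xi_g|_\infty+O(1)\ll\log(2+\|\xi_g\|_\infty).$$

For $Z\in\g_j(\R)$, the right derivative of $\varphi_\xi$ at $g$ in the direction $\Ad(k_\infty)^{-1}Z$ has modulus $2\pi|B(\xi_g,Z)|_\infty|\varphi_\xi(g)|$. So $\|\xi_g\|_\infty^2|\varphi_\xi|^2\ll\sum_i|(Z_i\varphi)_\xi|^2$, and Bessel's inequality gives $\int_{H>0}\|\xi_g\|_\infty^2\,d\fm\ll\Lambda^2$. Since $\fm(H>0)\le1$ and
$$\log(2+y)\le\log(2+\Lambda)+y/(2+\Lambda),$$
the integral in \eqref{sum} is $O(\log(2+\Lambda))$. $\Box$

For $g_1,g_2,g_3\in G(\R)$ and $h\ge0$, let $\Tc(h)\subset X$ be the set of $g$ for which there are three {\em distinct} cusps $\zeta_i$ with $H_{\zeta_i}(gg_i)>h$.

\begin{prop}\label{three}
There is $c_1>0$ with the following property. If the $g_i^{\pm1}$ have norm at most $e^T$ on $V(\R)$, with $T\ge1$, then every Hecke eigenfunction satisfies
$$\mu_\varphi(\Tc(h))\ll Te^{-c_1h}.$$
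\end{prop}

{\it Proof.} By \eqref{two}, the triple $(\zeta_i)$ is determined by $g\in\Tc(0)$. So $\Tc(0)$ is identified with a subset of the disjoint union of the spaces $\Gamma_v\backslash G(\A)/K_f$. Here $v$ runs over representatives of the $G(\Q)$-orbits of triples, normalized as in Section 3, and $\Gamma_v\subset G(\Q)$ is the stabilizer of the three cusps. It acts on $v$ by $\pm1$, so it contains $S(\Q)$ with finite index.

On these spaces put
$$n_{i,w}=\log\|g_w^{-1}v_i\|_w-\tfrac12\log|\beta|_w.$$
At each place $n_{i,w}+n_{i',w}\ge0$ for $i\ne i'$, and $\ell_p\log p=2\max_in_{i,p}$. It follows that $0\le\max_in_{i,w}\le\sum_in_{i,w}$. Summing over all places we get, on $\Tc(0)$,
\begin{equation}\label{count}
\sum_{p\ {\rm good}}\ell_p\log p\le2\sum_{i,w}n_{i,w}=-2\sum_iH_{\zeta_i}(g)\le6T.
\end{equation}

The three functions $H_{\zeta_i}(gg_i)+n_{i,p}$ do not depend on $g_p$. Let ${\mathcal E}$ be the set where all three exceed $h$. The integrability required for \eqref{glob} follows from \eqref{mult}. If $\ell_p=0$ all the $n_{i,p}$ vanish, and if $\ell_p\le C$ they are at most $C\log p$. So for good $p\le e^{h/C}$, summing \eqref{glob} over $v$ gives
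$$\mu_\varphi(\Tc(h),\ \ell_p=0)\le C\,\mu_\varphi(\Tc(0),\ \ell_p>0).$$
We now sum over $p$ as in \eqref{sum}, and use \eqref{count}. $\Box$

\section{The Microlocal Lift and Cusp Excursions}

Let $\varphi$ be an $\varepsilon$-regular Hecke--Maass cusp form, and let $G_*$ and $\nu$ be as in Definition \ref{reg}. Let $\g_*$ be the Lie algebra of $G_*$, let $K_*=K_\infty\cap G_*$, and let $\fa\subset\g_*$ be a Cartan subspace, identified with its dual by $B$. We fix $Z_0\in\fa$ such that $\mu(Z_0)\ne0$ for all nonzero weights $\mu$ of $\fa$ on $V(\R)$, and put $a_t=\exp(tZ_0)$.

\begin{prop}\label{lift}
There is $c_2>0$, independent of $\varphi$, and a Hecke eigenfunction $\tilde\varphi$ with the following property. Let $f$ be a smooth real $K_\infty$-invariant function on $X$, bounded together with all its derivatives, and let $f_t(x)=f(xa_t)$. Then
$$|\mu_{\tilde\varphi}(f_t)-\mu_\varphi(f)|\ll_\varepsilon\Lambda^{-c_2}\|f\|_{C^1}\qquad(0\le t\le c_2\log\Lambda).$$
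\end{prop}

{\it Proof.} We may assume that $\Lambda$ is large and $\|f\|_{C^1}\le1$. Write $\nu=r\hat\nu$ with $|\hat\nu|=1$. Then $r\asymp_\varepsilon\Lambda$, and $\hat\nu$ lies in a compact set of regular elements.

The representation $\pi$ of $G_*$ generated by $\varphi$ is the spherical principal series with parameter $i\nu$, which is irreducible by Bruhat's theorem (\cite{Kn}, Chapter VII). All its unit vectors are Hecke eigenfunctions. We realize it in the compact picture, on functions on $K_*$, so that $\varphi$ is the constant function $1$. For $Z\in\g_*$,
\begin{equation}\label{model}
\pi(Z)=ir\,b_Z+\partial_Z,\qquad b_Z(k)=B(\hat\nu,\Ad(k)Z),
\end{equation}
where $\partial_Z$ is a first order differential operator independent of $\nu$. Let $b=b_{\hat\nu}$, so that $1-b(k)=\frac12|\Ad(k)^{-1}\hat\nu-\hat\nu|^2$. Fix $q\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put
$$u=q(L^2(1-b)),\qquad\tilde\varphi=u/\|u\|,\qquad L=r^\eta,$$
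where $\eta>0$ is small in terms of $G$. One has $\|u\|^2\gg L^{-d}$, with $d=\dim K_*$.

We first compare $\tilde\varphi$ with $\varphi$. Fourier inversion gives $u=\int e^{isb}\,dm(s)$, with $\int|s|^n\,d|m|\ll L^{2n}$ for $n\le2$. By Taylor's formula, $\pi(\exp(s\hat\nu/r))1=e^{isb}+O((1+s^2)/r)$ in norm. So the operator $O_L=\int\pi(\exp(s\hat\nu/r))\,dm(s)$ has bounded norm, and $O_L1=u+O(L^4/r)$. Let $M_f$ be the compression to $\pi$ of multiplication by $f$. As $f$ is Lipschitz, $\|[O_L,M_f]\|\ll L^2/r$. The vector $M_f1$ is $K_*$-invariant, so it equals $\mu_\varphi(f)\cdot1$. Therefore
$$\la M_fu,u\ra=\la O_LM_f1,O_L1\ra+O(L^4/r)=\mu_\varphi(f)\|u\|^2+O(L^4/r),$$
and for small $\eta$
\begin{equation}\label{proj}
\mu_{\tilde\varphi}(f)=\mu_\varphi(f)+O(1/L).
\end{equation}

We next prove invariance. On the support of $u$ one has $b_Z=B(\hat\nu,Z)+O(1/L)$, and the derivatives of $u$ of order $n$ are $O(L^{2n})$. For bounded $n$ and small $\eta$, \eqref{model} thus gives
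\begin{equation}\label{loc}
\pi(Z_1\cdots Z_n)\tilde\varphi=(ir)^n\prod_lB(\hat\nu,Z_l)\,\tilde\varphi+O(r^n/L).
\end{equation}
Let $J$ be one of a fixed set of homogeneous generators of the invariant polynomials on $\g_*$, of degree $n$. Its symmetrization is central in the enveloping algebra, and acts on $\pi$ by a scalar. So its commutator with multiplication by $f_t$ has zero expectation in $\tilde\varphi$. For a monomial, this commutator is
$$[Z_1\cdots Z_n,\,f_t]=\sum_lZ_1\cdots Z_{l-1}\,(Z_lf_t)\,Z_{l+1}\cdots Z_n.$$
We move the left factors to the other side of the inner product, and apply \eqref{loc} on both sides. After division by $(ir)^{n-1}$ we obtain
$$\mu_{\tilde\varphi}\big(\nabla J(\hat\nu)f_t\big)\ll\|f_t\|_{C^1}/L.$$
By Chevalley's restriction theorem, the gradients $\nabla J(\hat\nu)$ span the center of the centralizer of $\hat\nu$. This space is the same for all regular $\hat\nu\in\fa$, and it contains $\fa$. So $Z_0$ is a combination of the gradients with coefficients $O_\varepsilon(1)$, and
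$$\frac{d}{dt}\mu_{\tilde\varphi}(f_t)=\mu_{\tilde\varphi}(Z_0f_t)\ll_\varepsilon\|f_t\|_{C^1}/L\ll e^{Ct}/L.$$
Integrating, and using \eqref{proj}, we get the result for small $c_2$. $\Box$

{\it Proof of Theorem \ref{main}.} It is enough to show that $\mu_\varphi(h<\hgt\le h+1)$ decays exponentially for $h\ge2$. We take the same $c_1$ in Propositions \ref{high} and \ref{three}, and put $T=e^{c_1h/2}$. If $T>c_2\log\Lambda$, Proposition \ref{high} gives the bound $O(e^{-c_1h/2})$. So assume $T\le c_2\log\Lambda$.

Fix a smooth function $0\le f^\circ\le1$ on $\R$, equal to $1$ on $[0,1]$ and supported in $(-1,2)$. Let $f=\sum_\zeta f^\circ(H_\zeta-h)$. By \eqref{two} at most one term is nonzero at any point, and the derivatives of $f$ are bounded independently of $h$. Put
$$\Phi_\zeta(g)=\frac1T\int_0^Tf^\circ(H_\zeta(ga_t)-h)\,dt,\qquad\Phi=\sum_\zeta\Phi_\zeta\le1.$$
By Proposition \ref{lift} and H\"older's inequality,
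$$\mu_\varphi(f)\le\mu_{\tilde\varphi}(\Phi^3)^{1/3}+O_\varepsilon(e^{-T}).$$

A single cusp contributes little to $\Phi$. Indeed, by Lemma \ref{weights}, the function $t\mapsto-H_\zeta(ga_t)$ is, up to $O(1)$, a maximum of affine functions with the nonzero slopes $-\mu(Z_0)$. Each of these stays within $O(1)$ of $-h$ only for a bounded time. Hence $\Phi_\zeta\ll1/T$, and the terms of $\Phi^3$ in which two cusps coincide add up to at most $3\Phi\sum_\zeta\Phi_\zeta^2\ll1/T$.

The sum of the other terms is at most the average, over $(t_1,t_2,t_3)\in[0,T]^3$, of the characteristic function of the set $\Tc(h-1)$ attached to $g_i=a_{t_i}$. Proposition \ref{three}, applied to $\tilde\varphi$, then gives
$$\mu_{\tilde\varphi}(\Phi^3)\ll T^{-1}+Te^{-c_1h}\ll e^{-c_1h/2}.$$
Thus $\mu_\varphi(f)\ll_\varepsilon e^{-c_1h/6}$, which proves the first statement.

Suppose finally that all simple factors of $G(\R)$ have real rank one. One of them carries a fixed proportion of the Laplace eigenvalue. So all Hecke--Maass cusp forms with large $\Lambda$ are $\varepsilon$-regular for a fixed $\varepsilon$. Those with bounded $\Lambda$ are covered by Proposition \ref{high}. $\Box$

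\end{document}
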